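\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathbb F}

\title[$\vee$-systems of rank at least eight]{Calogero--Moser operators in infinite dimension and $\vee$-systems of rank at least eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Real $\vee$-systems are classified in all ranks $n\ge 8$. An irreducible one is either the root system $E_8$ or a member of the families $A_n(c)$, $B_n(c)$, which are reductions of the structures attached to the rational Calogero--Moser operators in infinite dimension. More generally, all complex Dunkl systems of rank $n\geq 8$ with positive weights are found.
\end{abstract}

\section{Introduction}

When written in the power sums $p_a=z_1^a+\dots+z_N^a$, the gauged rational Calogero--Moser operator depends on the number of particles only through $p_0=N$. Sergeev and Veselov \cite{SV} made $p_0$ a free parameter and obtained the operator
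$$
\mathbf L=\sum_{a,b\geq 1}p_{a+b-2}\partial_{a}\partial_{b}-k\sum_{a,b\geq 0}p_{a}p_b \partial_{a+b+2} +(1+k)\sum_{a \geq 2}(a-1) p_{a-2}\partial_a,
$$
where $\partial_a=a\,\partial/\partial p_a$. They also considered its $BC$ version $\mathcal B$, with the second order part $\sum p_{a+b-1}\partial_a\partial_b$. Finite-dimensional systems are recovered by the substitutions
\begin{equation}\label{subs}
p_a=\sum_i c_iz_i^a,\qquad a\geq 0 .
\end{equation}
If all the masses $c_i$ are equal to $1$ or $k^{-1}$, this leads to the deformed Calogero--Moser operators related to Lie superalgebras \cite{SV1,SV2}. For arbitrary positive masses the operator itself does not survive. Its symbol does, and so does an associative multiplication of vector fields (see Section 2). The resulting structures are examples of Veselov's {\it $\vee$-systems} \cite{V}.

We are going to show that in rank greater than 8 there are no other irreducible real $\vee$-systems. It is convenient to work in the more general setting of Couwenberg, Heckman and Looijenga \cite{CHL}.

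Let $V$ be a Euclidean or Hermitian space of dimension $n$ over $\F=\mathbb R$ or $\mathbb C$. Let $\A$ be a finite set of non-zero vectors spanning $V$, considered up to proportionality and called {\it roots}. Let $w_\alpha>0$ be their {\it weights}. For a subspace $F\subset V$ put
$$
A_F=\sum_{\alpha\in\A\cap F}w_\alpha P_\alpha,
$$
where $P_\alpha$ is the orthogonal projection onto $\F\alpha$. We call $\A$ a {\it Dunkl system} of rank $n$ if
\begin{equation}\label{D}
\text{for every plane $\Pi\subset V$ each root in $\Pi$ is an eigenvector of $A_\Pi$.}
\end{equation}
This is the condition for the connection $d-\sum w_\alpha P_\alpha\, d\log(x,\alpha)$ to be flat \cite{CHL}. The system is {\it irreducible} if $\A$ is not a union of two non-empty mutually orthogonal subsets.

A real $\vee$-system is a spanning set of real covectors which satisfies (\ref{D}) for the Euclidean structure given by the form $\sum\alpha\otimes\alpha$ and the weights $w_\alpha=(\alpha,\alpha)$. This holds precisely when the function
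$$
\sum_{\alpha}\alpha(x)^2\log\alpha(x)^2
$$
solves the generalised WDVV equations \cite{V,FV2}. Thus real $\vee$-systems are real Dunkl systems.

There are two families, which we call {\it classical}. Let $c_i>0$ and let $e_i$ be orthogonal vectors with $(e_i,e_i)=1/c_i$.

\smallskip
$A_n(c)$ consists of the roots $e_i-e_j$, $1\le i<j\le n+1$, with the weights $c_i+c_j$.

\smallskip
$B_n^{(m)}(c)$, $m\geq2$, consists of the roots $e_i-\zeta e_j$, $1\le i<j\le n$, $\zeta^m=1$, with the weights $c_i+c_j$, and the roots $e_i$ with the weights $m(c_i+c_0)$. Here $c_0\geq-\min_{i\geq1} c_i$ is one more parameter, and the roots of weight zero are omitted.

\smallskip
The real families $A_n(c)$ and $B_n(c)=B_n^{(2)}(c)$ were found by Chalykh and Veselov \cite{CV}. Our main result is the following.

\begin{thm}\label{main}
Up to an isometry and a common factor of the weights, the irreducible Dunkl systems of rank $n\geq 8$ are

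{\em i)} the systems $A_n(c)$;

{\em ii)} the systems $B_n^{(m)}(c)$, where $m=2$ in the real case;

{\em iii)} the root system $E_8$ with equal weights.
\end{thm}

\begin{cor}\label{vee}
An irreducible real $\vee$-system of rank $n\geq8$ is linearly equivalent to $A_n(c)$, $B_n(c)$ or $E_8$.
\end{cor}

The classification problem for $\vee$-systems goes back to \cite{V}. Large classes of examples were constructed by Feigin and Veselov \cite{FV1,FV2} from restrictions of Coxeter systems and from generalised root systems. Schreiber and Veselov \cite{SchV} studied the deformations of the known systems of rank 3, and a finiteness theorem for irreducible real $\vee$-systems was recently obtained by de Borbon and Veselov \cite{BV}. In \cite{CHL} the Dunkl structures are studied on given reflection arrangements. The classification of finite Weyl groupoids by Cuntz and Heckenberger \cite{CH} has a similar shape, but there an integrality condition is assumed. As far as we know, neither real $\vee$-systems nor Dunkl systems had been classified in any rank $n\geq3$.

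Feigin and Veselov \cite{FV3} conjectured that the hyperplane arrangement of every $\vee$-system is free, and checked this for the known examples. Corollary \ref{vee} therefore proves their conjecture for the irreducible real systems of rank at least 8.

The main idea is to follow how the Coxeter number, which is the finite-dimensional counterpart of $p_0$, grows along chains of subsystems. In a non-classical system it must at least double over the last two steps. On the other hand, the orthogonal complement of the lightest irreducible plane has a large Coxeter number. For $n\geq10$ these two facts contradict each other. For $n=8,9$ they lead to a structure which turns out to be the configuration of 27 lines. This last part follows the pattern of the description of line systems at $60^\circ$ and $90^\circ$ by Cameron, Goethals, Seidel and Shult \cite{CGSS}. It uses a weighted version of the polynomial method of Delsarte, Goethals and Seidel \cite{DGS}.

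The proof is self-contained and does not use a classification in lower ranks. The ranks from 3 to 7 remain open.

\section{Classical $\vee$-systems and infinite dimension}

A real $\vee$-system defines the multiplication of vector fields
$$
\xi*\eta=\sum_{\alpha}w_\alpha\frac{\alpha(\eta)}{\alpha(x)}P_\alpha\xi ,
$$
whose associativity is the WDVV equation. Consider the derivations
$$
\xi_a=\sum_{b\geq1}p_{a+b-1}\partial_b,\qquad \eta_a=2\sum_{b\geq1}p_{a+b}\partial_b,\qquad a\geq0,
$$
of the algebra $\mathbb R[p_0,p_1,\dots]$. Up to constant factors they are the first order parts of the commutators $[\mathbf L,p_{a+1}]$ and $[\mathcal B,p_{a+1}]$.

We realise $e_i$ as the coordinate $x_i$ on the space with the metric $\sum c_i\,dx_i^2$. In type $A$ this adds to the $\vee$-system one trivial direction, that of the translations.

\begin{thm}\label{univ}
{\em i)} The substitution (\ref{subs}) with $z_i=x_i$ takes $\xi_a$ to $\sum x_i^a\,\partial/\partial x_i$. The multiplication of $A_n(c)$ is given for all $n$ and $c$ by
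$$
\xi_a*\xi_b=\sum_{r+s=a-1}(p_s\xi_{r+b}-p_{s+b}\xi_r).
$$

{\em ii)} The substitution (\ref{subs}) with $z_i=x_i^2$ takes $\eta_a$ to $\sum x_i^{2a+1}\partial/\partial x_i$. The multiplication of $B_n(c)$ is given by
$$
\tfrac12\,\eta_a*\eta_b=c_0\eta_{a+b}+\sum_{r+s=a}p_s\eta_{r+b}-\sum_{r+s=a-1}p_{s+b+1}\eta_r .
$$
\end{thm}

\begin{proof}
The images of the derivations are checked on the generators $p_b$. In type $A$ the $i$-th component of $\xi_a*\xi_b$ is
$$
\sum_{j\ne i}c_j\frac{(x_i^a-x_j^a)(x_i^b-x_j^b)}{x_i-x_j}=\sum_{j}c_j\sum_{r+s=a-1}x_i^rx_j^s(x_i^b-x_j^b),
$$
which gives i). In type $B$ the roots $x_i\pm x_j$ contribute twice the part, even in $x_j$, of the same summand with the exponents $2a+1$, $2b+1$. The root $x_i$ contributes $2(c_i+c_0)x_i^{2a+2b+1}$. This is the missing term $j=i$ plus $2c_0x_i^{2a+2b+1}$, and ii) follows.
\end{proof}

Thus by Corollary \ref{vee} every irreducible real $\vee$-system of rank $n\geq9$ is a reduction of one of these two infinite-dimensional multiplications. The Coxeter number $h$ defined in the next section equals $p_0$ in the first case and $2(p_0+c_0)$ in the second.

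\section{Flats and Coxeter numbers}

A {\it flat} is a subspace spanned by roots. The roots in a flat form a Dunkl system, and the flat is called irreducible if this system is. A two-dimensional flat with exactly three roots will be called a {\it triple}. We write $P_F$ for the orthogonal projection onto $F$ and $rr^*$ for the operator $x\mapsto(x,r)r$.

\begin{lemma}\label{basic}
{\em i)} For an irreducible flat $F$ we have $A_F=h_FP_F$ with some $h_F>0$. The total weight of the roots in $F$ is $h_F\dim F$.

{\em ii)} The plane spanned by two non-orthogonal roots contains a third root.

{\em iii)} Let the roots of a triple be normalised by $r_1+r_2+r_3=0$. Then there are positive $c_1,c_2,c_3,t$ such that
$$
(r_i,r_j)=-1/c_k,\qquad w_{r_k}=t(c_i+c_j),\qquad \{i,j,k\}=\{1,2,3\}.
$$
In particular, no two roots of a triple are orthogonal.
\end{lemma}

\begin{proof}
For a root $\alpha\in F$ the commutator $[A_F,P_\alpha]$ is the sum of $[A_\Pi,P_\alpha]$ over the two-dimensional flats $\Pi$ with $\alpha\in\Pi\subset F$. So it vanishes, and every root of $F$ is an eigenvector of the self-adjoint operator $A_F$. This proves i).

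The operator $w_\alpha P_\alpha+w_\beta P_\beta$ can be scalar on the plane of $\alpha,\beta$ only if $\alpha\perp\beta$. This proves ii).

For iii) put $\mu_i=w_{r_i}/|r_i|^2$, so that $\sum\mu_ir_ir_i^*=h_\Pi P_\Pi$. The Gram matrix of the vectors $(\mu_i/h_\Pi)^{1/2}r_i$ is then the orthogonal projection with the kernel spanned by $(\mu_i^{-1/2})$. Hence $(r_i,r_j)=-1/c_k$, where $c_k=\mu_i\mu_j\big(\sum\mu_l^{-1}\big)/h_\Pi$. The product $\mu_kc_k$ does not depend on $k$, and
$$
w_{r_k}=\mu_k\Big(\frac1{c_i}+\frac1{c_j}\Big)=\frac{\mu_kc_k}{c_1c_2c_3}(c_i+c_j).\qedhere
$$
\end{proof}

We call $h_F$ the {\it Coxeter number} of $F$. For a simply laced root system with the weights 2 it is the usual one. From now on $\A$ is irreducible and $h=h_V$.

Let $Y\ne V$ be an irreducible flat of dimension $r$. A {\it cover} of $Y$ is an irreducible flat of dimension $r+1$ containing $Y$. Let $d(Y)$ be the number of covers. Denote by $Y^\circ$ the set of roots lying neither in $Y$ nor in any of its covers, and by $w(Y^\circ)$ their total weight. All the roots in $Y^\circ$ are orthogonal to $Y$. Since $\A$ is irreducible, $d(Y)\geq1$.

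Write a cover as $Z=Y\oplus\F v$ with $v\perp Y$. Its roots outside $Y$ have the form $v+\lambda$, where $\lambda$ runs over a finite set $\Omega_Z\subset Y$. Put $\mu(\lambda)=w_{v+\lambda}/|v+\lambda|^2$. The blocks of the equality $A_Z=h_ZP_Z$ are
\begin{equation}\label{mom}
|v|^2\sum\mu(\lambda)=h_Z,\quad \sum\mu(\lambda)\lambda=0,\quad \sum\mu(\lambda)\lambda\lambda^*=(h_Z-h_Y)P_Y .
\end{equation}
Since $Z$ is irreducible, some $\lambda$ is non-zero. Therefore $h_Z>h_Y$ and $\Omega_Z$ spans $Y$.

The following trace identities are elementary (cf. \cite{CHL}).

\begin{lemma}
For an irreducible flat $Y\neq V$ of dimension $r$
\begin{equation}\label{mass}
h-h_Y=\sum_{Z}(h_Z-h_Y),
\end{equation}
where the sum is over the covers of $Y$, and
\begin{equation}\label{count}
w(Y^\circ)=(n-r-1)h-(d(Y)-1)h_Y .
\end{equation}
\end{lemma}

\begin{proof}
The first formula is the equality $P_YA_VP_Y=hP_Y$ combined with (\ref{mom}). Counting the total weight we have
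$$
nh=rh_Y+\sum_Z\big((r+1)h_Z-rh_Y\big)+w(Y^\circ),
$$
and (\ref{mass}) turns this into (\ref{count}).
\end{proof}

Both formulas can be applied inside any irreducible flat containing $Y$. If $Y$ has codimension at least 2, then $h_Z<h$ for every cover, so (\ref{mass}) implies $d(Y)\geq2$.

When $Y$ has codimension 2 we will repeatedly use the following remark. Let $Q\ne Y^\perp$ be a plane with $Q\cap Y=0$. Then $Q$ meets each cover in a line and meets $Y^\perp$ in at most a line. Hence
\begin{equation}\label{star}
\begin{array}{c}
\text{$Q$ contains at most one root from each cover,}\\
\text{at most one root from $Y^\circ$, and no other roots.}
\end{array}
\end{equation}

\section{Flats with two covers: the classical systems}

Note first that the classical systems satisfy (\ref{D}). Their two-dimensional flats are orthogonal pairs of roots, triples as in $A_2(c)$ and, for $B_n^{(m)}(c)$, the coordinate planes. For the triples one uses the identity
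$$
\sum_{i<j}c_ic_j(e_i-e_j)(e_i-e_j)^*=\Big(\sum c_i\Big)\,\mathrm{Id}-\Big(\sum c_ie_i\Big)\Big(\sum c_ie_i\Big)^* .
$$
For the coordinate plane $\Pi$ spanned by $e_i,e_j$ we have
\begin{equation}\label{coord}
A_\Pi=(mc_j+w_{e_i})P_{e_i}+(mc_i+w_{e_j})P_{e_j},
\end{equation}
which is scalar for the chosen weights. The system $E_8$ satisfies (\ref{D}) because its irreducible planes are of type $A_2$.

\begin{lemma}\label{two}
Let $n\geq3$ and let $Y$ be an irreducible flat of codimension $2$ with $d(Y)=2$. Then there are a basis $v_1,v_2$ of $Y^\perp$, a finite set $\Omega\subset Y\setminus\{0\}$ spanning $Y$, and a finite set of scalars $S\ni1$ with the following properties.

{\em i)} The roots outside $Y$ are $v_1+\lambda$ and $v_2+\lambda$ with $\lambda\in\Omega$, $v_1-\zeta v_2$ with $\zeta\in S$, and possibly $v_1$, $v_2$.

{\em ii)} For $\zeta\in S$ we have $\zeta\Omega=\Omega$, and $v_1+\zeta\lambda$, $v_2+\lambda$, $v_1-\zeta v_2$ form a triple for every $\lambda\in\Omega$.

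{\em iii)} If $\lambda,\lambda'\in\Omega$ and $\lambda\notin S\lambda'$, then $(\lambda,\lambda')=-(v_1,v_2)$.

{\em iv)} If $v_1$ or $v_2$ is a root, then $(v_1,v_2)=0$.
\end{lemma}

\begin{proof}
Let the covers be $Y\oplus\F v_i$, and let $\Omega_i$ be the corresponding sets with zero removed. By (\ref{count}) $w(Y^\circ)=h-h_Y>0$. The roots of $Y^\circ$ have the form $\beta=v_1-\zeta v_2$ with $\zeta\ne0$. After rescaling $v_2$ the set $S$ of such $\zeta$ contains 1.

A root $\beta$ cannot be orthogonal to both $v_1$ and $v_2$. Let for example $(\beta,v_2)\ne0$, and take $\lambda\in\Omega_2$. The plane through $\beta$ and $v_2+\lambda$ contains a third root. By (\ref{star}) this root is $v_1+\zeta\lambda$, and the plane is a triple. Hence $(\beta,v_1)\ne0$ as well, and the argument can be repeated with $v_1$ and $v_2$ exchanged. This gives $\Omega_1=\zeta\Omega_2$ for all $\zeta\in S$ and proves i) and ii).

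By (\ref{star}) the plane through $v_1+\lambda$ and $v_2+\lambda'$ has no third root unless $\lambda\in S\lambda'$. The planes through $v_1,\,v_2+\lambda$ and through $v_2,\,v_1+\lambda$ never have one. So iii) and iv) follow from Lemma \ref{basic} ii).
\end{proof}

\begin{thm}\label{class}
Let $n\geq4$. If some irreducible flat $Y$ of codimension $2$ has exactly two covers, then $\A$ is classical.
\end{thm}

\begin{proof}
We use the notation of Lemma \ref{two} and put $\kappa=-(v_1,v_2)$. The roots inside $Y$ are controlled by two remarks.

(a) A root $\gamma\in Y$ is non-orthogonal to some $v_1+\lambda$, since $\Omega$ spans $Y$. Their plane contains another root $v_1+\lambda'$. So $\gamma$ is proportional to $\lambda-\lambda'$, where $\lambda'\in\Omega$, or $\lambda'=0$ if $v_1$ is a root.

(b) Let $\lambda,\lambda'\in\Omega$ be distinct, with $v_1+\lambda$ and $v_1+\lambda'$ non-orthogonal. Suppose that no other root $v_1+\lambda''$ has $\lambda''$ on the affine line through $\lambda,\lambda'$. Then $\lambda-\lambda'$ is a root.

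\smallskip
{\it Case $S=\{1\}$.} All the products of distinct elements of $\Omega$ are equal to $\kappa$, so $\kappa$ is real. The relation $\sum\mu(\lambda)\lambda=0$ shows that $\kappa<0$. Hence $v_1$ and $v_2$ are not roots. If $\sum t_\lambda=0$, then
$$
\Big|\sum t_\lambda\lambda\Big|^2=\sum|t_\lambda|^2(|\lambda|^2-\kappa),
$$
so the points of $\Omega$ are affinely independent. They span $Y$ and are linearly dependent, so there are $n-1$ of them. For $\lambda\ne\lambda'$ the product $(v_1+\lambda,v_1+\lambda')$ equals $(v_1,v_1-v_2)$, which is non-zero by Lemma \ref{two} ii). By (a) and (b) the roots are exactly the edges $u_i-u_j$ of the simplex with the $n+1$ vertices $v_1,v_2$ and $-\lambda$, $\lambda\in\Omega$.

Disjoint edges span planes without other roots, so they are orthogonal. Hence $(u_j-u_i,u_k-u_i)$ does not depend on the choice of distinct $j,k\neq i$. By Lemma \ref{basic} iii) it equals $1/c_i$ with $c_i>0$, and the weight of $u_i-u_j$ is $t(c_i+c_j)$. Triples with a common root have the same $t$, so $t$ is constant. This is $A_n(c)$.

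\smallskip
{\it Case $S\ne\{1\}$.} Since $\dim Y\geq2$, there are non-proportional $\lambda,\lambda'\in\Omega$. For $\zeta\in S$, $\zeta\neq 1$, we have $\kappa=(\zeta\lambda,\lambda')=\zeta\kappa$, so $\kappa=0$. By Lemma \ref{two} iii) non-proportional elements of $\Omega$ are orthogonal, and the ratio of two proportional ones belongs to $S$. Since $\zeta\Omega=\Omega$ for $\zeta\in S$, the set $S$ is closed under multiplication. So it is the group of the $m$-th roots of unity for some $m\geq2$.

Thus there is an orthogonal basis $e_1=v_1$, $e_2=v_2$, $e_3,\dots,e_n$ of $V$ such that
$$
\Omega=\{-\zeta e_j:\ \zeta\in S,\ j\geq3\}.
$$
By (a) and (b) the roots are all the vectors $e_i-\zeta e_j$ and some of the $e_i$. Put $c_i=|e_i|^{-2}$. Lemma \ref{basic} iii) shows that the weight of $e_i-\zeta e_j$ is $t(c_i+c_j)$ with constant $t$, and we may assume that $t=1$. The root $e_i-e_j$ must be an eigenvector of the operator (\ref{coord}), where $w_{e_i}=0$ if $e_i$ is not a root. Hence $w_{e_i}-mc_i$ does not depend on $i$. This is $B_n^{(m)}(c)$.
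\end{proof}

\section{The lightest plane}

In this and the next section $\A$ is irreducible, non-classical and of rank $n\geq8$. By Theorem \ref{class} and (\ref{count}), every irreducible flat $Y$ of codimension 2 satisfies
\begin{equation}\label{half}
d(Y)\geq3,\qquad h_Y\le h/2,\qquad\text{and}\quad d(Y)=3\ \text{ if }\ h_Y>h/3 .
\end{equation}

\begin{lemma}\label{third}
If an irreducible flat $Y$ has codimension at least $3$, then $h_Y\le h/3$.
\end{lemma}

\begin{proof}
Passing to covers we may assume that the codimension is 3. Suppose that $h_Y>h/3$ and put $D=d(Y)$. By (\ref{count}) $(D-1)h_Y\le2h$, so $D\le6$. By (\ref{mass}) and (\ref{half}) $h-h_Y\le D(h/2-h_Y)$, so $D>4$.

View the covers of $Y$ as $D$ points in the projective plane of $V/Y$. The sum of two covers is irreducible. Conversely, an irreducible flat of dimension $\dim Y+2$ containing $Y$ contains at least two covers of $Y$. Thus the covers of a point $Z$ are the lines joining it to the other points. By (\ref{half}) each point lies on exactly three such lines.

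It follows that no line contains four points, since a point outside it would lie on four lines. So each point lies on exactly $D-4$ lines with three points. For $D=5$ these lines would split the five points into groups of three, which is impossible.

Therefore $D=6$ and the points are the vertices of a complete quadrilateral. Its three diagonals $T_1,T_2,T_3$ contain two points each, cover all six points and are not concurrent. Formula (\ref{count}) inside $T_j$ shows that the roots of $Y^\circ$ in $T_j$ have the total weight $h_{T_j}-h_Y$. By (\ref{mass}), applied in each $T_j$ and in $V$, these three numbers add up to $h-h_Y$. A root of $Y^\circ$ belongs to at most two diagonals, so
$$
h-h_Y\le 2w(Y^\circ)=2(2h-5h_Y).
$$
This means that $h_Y\le h/3$, a contradiction.
\end{proof}

Choose an irreducible two-dimensional flat $X$ with the smallest Coxeter number $h_X$.

\begin{thm}\label{light}
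{\em i)} The subspace $Y=X^\perp$ is an irreducible flat with exactly three covers.

{\em ii)} The plane $X$ is a triple. The covers of $Y$ meet $X$ in the three lines orthogonal to its roots.
\end{thm}

\begin{proof}
Let $W$ be a cover of $X$ and let a root $\alpha\in X$ lie in $s$ irreducible planes of $W$. Then $s\geq2$. The formula (\ref{mass}) for the line $\F\alpha$ in $W$ and the minimality of $h_X$ give
\begin{equation}\label{cover}
h_W\geq w_\alpha+s(h_X-w_\alpha).
\end{equation}
Let $\beta$ be a root of the smallest weight in $X$. There are at least three roots in $X$, so $w_\beta\le2h_X/3$. By (\ref{cover}) $h_W-h_X\geq h_X/3$ for every cover $W$. Then (\ref{mass}) gives $d(X)h_X\le3(h-h_X)$, and by (\ref{count})
\begin{equation}\label{big}
w(X^\circ)\geq(n-6)h+4h_X>\frac{n-2}{3}\,h .
\end{equation}

The roots orthogonal to $X$ span a flat of dimension at most $n-2$. Their total weight is $\sum h_{Y_j}\dim Y_j$, where $Y_j$ are the irreducible components of this flat. By (\ref{big}) one of the components has the Coxeter number greater than $h/3$. By Lemma \ref{third} it is the whole of $X^\perp$, and i) follows from (\ref{half}).

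Now we have $w(X^\circ)\le(n-2)h_Y\le(n-2)h/2$. By (\ref{count})
$$
(d(X)-1)h_X\geq\frac{n-4}2\,h\geq2h .
$$
So by (\ref{mass}) there is a cover $W$ of $X$ with
\begin{equation}\label{small}
h_W<\tfrac32h_X .
\end{equation}
Apply (\ref{cover}) to this $W$ and $\alpha=\beta$. If $s\geq3$, then $h_W\geq5h_X/3$, which is false. So $s=2$, and then $w_\beta>h_X/2$. The total weight of $X$ is $2h_X$, so $X$ is a triple. One of its other two roots has weight less than $3h_X/4$. By (\ref{cover}) and (\ref{small}) this root also lies in only two irreducible planes of $W$.

We apply Lemma \ref{two} to the system $W$ and the flat $\F\beta$, taking $X$ as the first cover. No root of the triple $X$ is orthogonal to $\beta$. So $v_1$ is not a root and $\Omega$ consists of two elements $\lambda,\lambda'$. Each of the roots $v_1+\lambda$, $v_1+\lambda'$ lies in $X$ and in $|S|$ other triples. Hence $S=\{1\}$. Then $(v_1,v_2)=-(\lambda,\lambda')$ is non-zero, because $\lambda,\lambda'$ are non-zero vectors on one line. So $v_2$ is not a root either.

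Thus $W$ has three roots outside $X$, namely $v_1-v_2$, $v_2+\lambda$ and $v_2+\lambda'$. They are orthogonal to $\beta$, $v_1+\lambda'$ and $v_1+\lambda$ respectively. Each of them lies in a triple with some root of $X$, so its projection to $X$ is non-zero. These roots belong neither to $Y$ nor to $Y^\perp=X$. Therefore they lie in the covers of $Y$, and their projections span the intersections of these covers with $X$. This proves ii).
\end{proof}

Note that for $n\geq10$ the first inequality in (\ref{big}) already gives $h_Y>h/2$, which contradicts (\ref{half}).

\section{Flats with three covers and the root system $E_8$}

We keep the notation $X$ and $Y=X^\perp$ of Theorem \ref{light}. By Lemma \ref{basic} iii) the roots of $X$ can be written as $v_i-v_j$, where $v_1,v_2,v_3\in X$ satisfy
$$
(v_i,v_j)=\frac{\delta_{ij}}{c_i}-\frac1C,\qquad C=c_1+c_2+c_3,\qquad \sum c_iv_i=0 .
$$
The weights are proportional to $c_i+c_j$. The vector $v_k$ is orthogonal to $v_i-v_j$, so the covers of $Y$ are $Z_k=Y\oplus\F v_k$. The vectors $v_k$ are not roots, and $Y^\circ$ consists of the three roots of $X$.

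\begin{lemma}\label{sym}
The three sets $\Omega_{Z_k}$ coincide, and $c_1=c_2=c_3$.
\end{lemma}

\begin{proof}
Let $\lambda\in\Omega_{Z_1}$. The roots $v_1-v_2$ and $v_1+\lambda$ are non-orthogonal. By (\ref{star}) the only other possible roots in their plane are $v_2+\lambda$ and $c_3v_3-(c_1+c_2)\lambda$. The last vector is orthogonal to $v_1-v_2$, and a triple has no orthogonal roots. Hence $v_2+\lambda$ is a root. By symmetry the three sets coincide, and we denote them by $\Omega$.

Call two non-proportional elements $\lambda,\lambda'\in\Omega$ {\it linked} if $(\lambda,\lambda')\ne1/C$. We claim that linked pairs exist. Suppose not. If $\lambda$ and $s\lambda$ belong to $\Omega$, their products with a non-proportional element are both $1/C$, so $s=1$. Then all the products in $\Omega$ are positive, which contradicts $\sum\mu(\lambda)\lambda=0$.

Choose a linked pair with the largest $|\lambda\wedge\lambda'|$, and let $\{i,j,k\}=\{1,2,3\}$. The roots $v_i+\lambda$ and $v_j+\lambda'$ are non-orthogonal, and their plane meets $X$ only in zero. By (\ref{star}) it is a triple whose third root is $v_k+\lambda''$, where
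$$
c_i\lambda+c_j\lambda'+c_k\lambda''=0 .
$$
This root is not orthogonal to $v_i+\lambda$, so $\lambda,\lambda''$ are linked. Since $|\lambda\wedge\lambda''|=(c_j/c_k)|\lambda\wedge\lambda'|$, we have $c_j\le c_k$ for all $j\ne k$.
\end{proof}

Rescaling the vectors and the weights, we may now assume that
$$
(v_i,v_j)=\delta_{ij}-\tfrac13,\qquad v_1+v_2+v_3=0,\qquad w_{v_i-v_j}=2,\qquad h_X=3 .
$$

\begin{lemma}\label{code}
{\em i)} The number $\mu(\lambda)$ is the same for the three covers, and $\mu(\lambda)\geq1$.

{\em ii)} Put $u(\lambda)=\mu(\lambda)\big(|\lambda|^2-\frac13\big)$. Then either $u(\lambda)=1$ or $u(\lambda)\le0$.

{\em iii)} For distinct $\lambda,\lambda'\in\Omega$ the product $(\lambda,\lambda')$ is real and does not exceed $\frac13$.
\end{lemma}

\begin{proof}
Consider the plane $Q$ through $\beta=v_1-v_2$ and $v_1+\lambda$. Put $y=\lambda-v_3/2$, so that $y\perp\beta$ and $|y|^2=|\lambda|^2+\frac16$. The roots of $Q$ are $\beta$, $v_1+\lambda=y+\beta/2$, $v_2+\lambda=y-\beta/2$ and possibly $v_3-2\lambda=-2y$. Let $w'\geq0$ be the weight of the last one.

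The operator $A_Q$ is scalar. Its off-diagonal entry in the basis $\beta,y$ shows that $\mu(\lambda)$ is the same for $Z_1$ and $Z_2$, and by symmetry for $Z_3$. Its diagonal entries give
$$
h_Q=2+\mu(\lambda)=2\mu(\lambda)\big(|\lambda|^2+\tfrac16\big)+w' .
$$
Since $h_Q\geq h_X=3$, we get $\mu(\lambda)\geq1$. We also get $u(\lambda)=1-w'/2\le1$. In particular, $|\lambda|^2\le\frac43$ for all $\lambda\in\Omega$. If $w'>0$, then $-2\lambda\in\Omega$, so $|\lambda|^2\le\frac13$ and $u(\lambda)\le0$. This proves i) and ii).

For iii) consider the plane through $v_1+\lambda$ and $v_2+\lambda'$. It contains a root of $X$ only if $\lambda'=-2\lambda$ or $\lambda=-2\lambda'$, and then $(\lambda,\lambda')<0$. Otherwise, by (\ref{star}), either the two roots are orthogonal or they form a triple with $v_3-\lambda-\lambda'$. In the latter case the three vectors add up to zero, and Lemma \ref{basic} iii) applies. In both cases $(v_1+\lambda,v_2+\lambda')=(\lambda,\lambda')-\frac13$ is real and non-positive.
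\end{proof}

\begin{thm}\label{E8}
The system $\A$ is $E_8$ with equal weights.
\end{thm}

\begin{proof}
By (\ref{mom}) the three covers have the same Coxeter number $h_Y+\sigma$. The formulas (\ref{mass}) and (\ref{count}) read
$$
h=h_Y+3\sigma,\qquad 6=h-2h_Y,
$$
so $h_Y=3\sigma-6$. Since $|v_k|^2=\frac23$, the relations (\ref{mom}) become
\begin{equation}\label{design}
\sum\mu(\lambda)=6\sigma-9,\quad \sum\mu(\lambda)\lambda=0,\quad \sum\mu(\lambda)\lambda\lambda^*=\sigma P_Y .
\end{equation}
Put $U=\sum u(\lambda)$. Taking the trace of the last relation we find
\begin{equation}\label{U}
U=(n-2)\sigma-(2\sigma-3)\geq4\sigma+3,
\end{equation}
with equality only for $n=8$. On the other hand $u\le1\le\mu$, so $U\le6\sigma-9$. Hence $\sigma\geq6$.

To get the opposite bound consider the third moments
$$
T(\lambda)=\sum_{\lambda'}\mu(\lambda')(\lambda,\lambda')^3 .
$$
They satisfy
\begin{equation}\label{pos}
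\sum_\lambda\mu(\lambda)T(\lambda)=\Big|\sum_\lambda\mu(\lambda)\,\lambda\otimes\lambda\otimes\lambda\Big|^2\geq0 .
\end{equation}
We claim that for every $\lambda\in\Omega$
\begin{equation}\label{T}
\mu(\lambda)T(\lambda)\le\frac{5\sigma-12}{9}\,\mu(\lambda)-(\sigma-4)\,u(\lambda).
\end{equation}

Suppose first that $u(\lambda)\le0$. Then $(\lambda,\lambda')\le\frac13$ for all $\lambda'$, including $\lambda'=\lambda$. So
$$
T(\lambda)\le\frac13\sum_{\lambda'}\mu(\lambda')(\lambda,\lambda')^2=\frac{\sigma|\lambda|^2}3\le\frac\sigma9<\frac{5\sigma-12}9,
$$
and (\ref{T}) holds.

Now let $u(\lambda)=1$. Put $x=1/\mu(\lambda)$, so that $|\lambda|^2=x+\frac13$, and put $g=g(\lambda')=\frac13-(\lambda,\lambda')$. Summing over all $\lambda'\in\Omega$ we have by (\ref{design})
\begin{gather*}
\sum\mu(\lambda')g=2\sigma-3,\qquad \sum\mu(\lambda')g^2=\sigma(1+x)-1,\\
\sum\mu(\lambda')g^3=\frac{5\sigma-3}9+\sigma x-T(\lambda).
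\end{gather*}
By Lemma \ref{code} iii) $g\geq0$ for $\lambda'\ne\lambda$, while $g(\lambda)=-x$. Therefore
\begin{equation}\label{LP}
\sum_{\lambda'}\mu(\lambda')\,g\Big(g-\frac{1+x}2\Big)^2\geq-\Big(\frac{1+3x}2\Big)^2 .
\end{equation}
Substituting the three sums we obtain
$$
T(\lambda)\le\frac{\sigma+3}{18}+x-\frac{\sigma-3}2\,x^2 .
$$
Multiplying by $\mu(\lambda)$ and using the inequality $x\geq2-\mu(\lambda)$ we get (\ref{T}).

Now sum (\ref{T}) over $\Omega$. By (\ref{design}), (\ref{U}) and (\ref{pos})
$$
(\sigma-4)(4\sigma+3)\le(\sigma-4)U\le\frac{(5\sigma-12)(2\sigma-3)}3 .
$$
The inequality between the outer terms is $\sigma^2\le36$. Thus $\sigma=6$ and all the inequalities used are equalities. It follows that $n=8$, $h=30$ and $U=\sum\mu(\lambda)=27$. Hence $\mu(\lambda)=u(\lambda)=1$ and $|\lambda|^2=\frac43$ for all $\lambda$. The equality in (\ref{LP}) shows that $(\lambda,\lambda')$ is $\frac13$ or $-\frac23$ for $\lambda\ne\lambda'$.

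The vectors $v_i+\lambda$ therefore have the squared length 2 and integer products, so they generate an integral lattice. The roots $v_i-v_j$ are vectors of squared length 2 in this lattice.

A root $\gamma\in Y$ lies in an irreducible plane with some $v_1+\lambda$. The other roots of this plane have the same form. They cannot be pairwise orthogonal, since then the plane would be a triple with two orthogonal roots. So $\gamma$ is proportional to a vector $\lambda-\lambda'$ with $(\lambda,\lambda')=\frac13$, which again has the squared length 2.

Thus all the roots are represented by vectors of squared length 2 in a positive definite integral lattice. By Lemma \ref{basic} ii) every irreducible plane is a full root system $A_2$, and by Lemma \ref{basic} iii) its weights are equal. So $\pm\A$ is an irreducible simply laced root system with all the weights equal to 2. It has rank 8 and Coxeter number 30, so it is $E_8$.
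\end{proof}

Theorem \ref{E8} completes the proof of Theorem \ref{main}. Corollary \ref{vee} is its case $\F=\mathbb R$.

\section{Concluding remarks}

The assumption $n\geq8$ cannot be weakened without extending the list. In rank 7 one has $E_7$ and the restriction of $E_8$ to a mirror, and in lower ranks there are many more examples \cite{FV1,FV2,CHL}. Theorem \ref{class} and the bounds (\ref{half}) hold in all ranks $n\geq4$. What fails for $n\le7$ is the second inequality in (\ref{big}), so that the flat orthogonal to the lightest plane may be reducible or may have more than three covers.

Positivity of the form and of the weights was used throughout. Our results therefore do not cover the complex $\vee$-systems with indefinite or non-real parameters, which also appear in the theory of Lie superalgebras \cite{SV1,FV2}. It would be interesting to know whether the two multiplications of Theorem \ref{univ} remain universal in large rank in that setting.

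\end{document}
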